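\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb, amsmath, enumerate, amsfonts, amsthm, url}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{A Single Exponential Bound for Brauer Configurations}
\author{Claude}
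\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $r$-colouring of $\{1,\dots,N\}$ contains a monochromatic set $\{x,d,x+d,x+2d\}$ once $N\geq\exp(r^{C})$, where $C$ is an absolute constant. The best previous bound was doubly exponential, and the new one is optimal apart from the value of $C$. We also obtain single exponential bounds for Brauer configurations in multiplicatively syndetic sets. The proof is a density increment argument on level sets of quadratic forms, in which the increment does not deteriorate as the level sets become sparse.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{secIntro}

Brauer \cite{Bra28} showed that, however the positive integers are finitely coloured, one can find arbitrarily long arithmetic progressions whose terms and common difference all receive the same colour. This contains the theorems of both Schur and van der Waerden. The first case which is neither translation invariant nor governed by classical Fourier analysis is that of the \emph{Brauer configuration}
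\begin{equation}\label{eqnBrauer}
\{x,\ d,\ x+d,\ x+2d\}\qquad(x,d\in\N).
\end{equation}
We write $\rB(r)$ for the least $N$ such that every $r$-colouring of $[N]=\{1,\dots,N\}$ contains a monochromatic set of this form. In this paper we determine the order of magnitude of $\log\log\rB(r)$.

\subsection{Brauer Configurations}

Chapman \cite[Theorem 1.4]{Chapman} bounded $\rB(r)$ by a tower of height $(1+o(1))r$. Chapman and Prendiville \cite[Theorem 1.2]{CP} reduced this to
\begin{equation*}
\rB(r)\leq\exp\exp\left(O(r\log^{2}r)\right),
\end{equation*}
which appears to be the best bound on record. They also gave a double exponential bound for Brauer configurations of every length, and Sanders \cite{SanBoot} independently did so for every partition regular linear system. For a single linear equation, single exponential bounds are due to Cwalina and Schoen \cite{CwS}, with a recent improvement by Sanders \cite{SanRado}. Prendiville \cite{Pre24} obtained an analogous bound for (\ref{eqnBrauer}) in the model setting of $\mathbb{F}_{p}^{n}$; see also the discussion in \cite{SanMod}. Our main theorem gives such a bound in the integers.

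\begin{theorem}[Single exponential bound for $\rB(r)$]\label{thmMain}
There is an absolute constant $C$ such that the following holds for all $r\geq2$. If $N\geq\exp(r^{C})$, then in any $r$-colouring of $[N]$ there are at least $\exp(-r^{C})N^{2}$ pairs $(x,d)$ for which (\ref{eqnBrauer}) is monochromatic. In particular,
\begin{equation*}
\rB(r)\leq\exp\left(r^{O(1)}\right).
\end{equation*}
\end{theorem}

Both assertions are optimal apart from the value of $C$. Indeed, colour $n$ by the largest $j\leq r-1$ with $2^{j}\mid n$. Every monochromatic configuration then consists of multiples of $2^{r-1}$. Hence there are at most $4^{1-r}N^{2}$ of them, and $\rB(r)\geq2^{r}$. Together with Theorem \ref{thmMain}, this shows that $\log\log\rB(r)$ has order $\log r$.

We do not prove a single exponential bound for colourings and longer Brauer configurations, which would require structure of degree three and higher. Our constant $C$ is large, and we do not know whether $\rB(r)\leq\exp(r^{1+o(1)})$.

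\subsection{Multiplicatively Syndetic Sets}

For a non-empty finite set $F\subset\N$, a set $S\subseteq\N$ is \emph{multiplicatively $F$-syndetic} if it meets $n\cdot F$ for all $n\in\N$. Put $M=\max F$. Chapman \cite[Theorem 1.3]{Chapman} found a Brauer configuration in $S\cap[N]$ whenever $M\leq\exp(c\sqrt{\log\log N})$. Theorem \ref{thmMain} extends this range to $M\leq(\log N)^{c}$, and gives more when $F$ is sparse.

\begin{corollary}[Syndetic Brauer]\label{corSyn}
If $S$ is multiplicatively $F$-syndetic, $|F|\geq2$, and $N\geq M\exp(|F|^{O(1)})$, then $S\cap[N]$ contains a Brauer configuration.
\end{corollary}

Syndetic sets are easier to handle than colour classes because they are necessarily dense. For them, a similar bound for every length follows quickly from recent work on Szemer\'edi's theorem.

\begin{theorem}[Progressions with syndetic common difference]\label{thmLong}
For each $k\geq3$ there is a constant $C(k)$ with the following property. Let $S$ be multiplicatively $F$-syndetic, and let $A\subseteq[N]$ have size at least $\delta N>0$. If
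\begin{equation*}
N\geq M\exp\left(\left(2+|F|\log(2/\delta)\right)^{C(k)}\right),
\end{equation*}
then $A$ contains a $k$-term progression with common difference in $S$. In particular, $S\cap[N]$ contains a set $\{x,d,x+d,\dots,x+(k-1)d\}$ once $N\geq\exp((2+|F|\log M)^{O_{k}(1)})$.
\end{theorem}

For $k=3$ this rests on the theorem of Kelley and Meka \cite{KM}, and it improves \cite[Theorem 4.1]{Chapman}. For $k\geq4$ it rests on the preprint \cite{OAI}. Theorem \ref{thmMain} uses neither result.

\subsection{Outline of the Argument}

Like Chapman and Prendiville, we increment the sum over all colours of the maximal density of that colour on a structured set. Their structured sets are progressions. Each step then replaces $N$ by a small power of $N$, and this is the source of the second exponential.

We work instead on smoothed level sets of a quadratic form $Q$, defined on a generalised progression $P$ and taking values in a torus $G$. Consider the following quantities, in this order: the dimension of $G$, the logarithm of its volume, the dimension of $P$, and $\log(N/|P|)$. We arrange that each step increases each of them by at most a polynomial in $r$ and the \emph{earlier} quantities in the list. After $r^{O(1)}$ steps they are all still of size $r^{O(1)}$. Bookkeeping of this triangular kind appears in Green and Tao's work on four-term progressions \cite{GT17}, from which we also take the idea of tracking the volume of a torus, and in \cite{OAI}.

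The level sets have density as small as $\exp(-r^{O(1)})$, yet each step must gain $r^{-O(1)}$. In $\mathbb{F}_{p}^{n}$, this is achieved by Prendiville's relative inverse theorem \cite{Pre24}, which is the closest earlier work. Our version (Proposition \ref{propInverse}) has three stages.
\begin{enumerate}[(i)]
\item A restriction estimate shows that many multiplicative derivatives of a colour class have a Fourier coefficient of relative size $r^{-O(1)}$.
\item We make the corresponding frequencies depend linearly on the shift, at the cost of keeping only an exponentially small proportion of the shifts.
\item Each surviving shift still has a large coefficient. Chang's lemma and the same restriction estimate therefore return an increment of size $r^{-O(1)}$.
\end{enumerate}
The loss in (ii) is paid for only in the dimension and size of $P$. We use weights with Lipschitz logarithm throughout, so that perturbing a level set causes a small relative error however sparse it is.

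\subsection*{Notation}

We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and $\lVert\cdot\rVert$ denotes distance to the origin in a torus. Integrals over tori are taken with respect to Haar probability measure. For a finite set $A$ we write $\E_{x\in A}$ for the average over $A$, and $\mu_{A}=1_{A}/|A|$. On $\Z^{n}$ we use counting measure, and $\hat{\gamma}(\xi)=\sum_{x}\gamma(x)e(-\xi\cdot x)$ for $\xi\in\T^{n}$. Implied constants are absolute unless stated otherwise, and $c$ and $C$ denote positive absolute constants which may vary between appearances.

A \emph{quadratic form} on $\Z^{n}$ with values in a torus $G$ is a map $Q(x)=\sum_{i\leq j}g_{ij}x_{i}x_{j}$ with $g_{ij}\in G$. Its \emph{polar form} is $\beta(x,y)=Q(x+y)-Q(x)-Q(y)$, so that $\beta(x,x)=2Q(x)$.

\section{Brauer Configurations in Syndetic Sets}\label{secSyn}

We first dispose of the statements about syndetic sets.

\begin{proof}[Proof of Corollary \ref{corSyn} given Theorem \ref{thmMain}]
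As in \cite{Chapman}, colour each $n\leq N/M$ by the least $t\in F$ with $tn\in S$. Theorem \ref{thmMain} gives a Brauer configuration in a single colour $t$, and its dilate by $t$ lies in $S\cap[N]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLong}]
We use the following statement, which is in \cite{KM} for $k=3$ and is \cite[Theorem 1.1]{OAI} in general. There is a constant $a_{k}$ such that a subset of $[N']$ of density $\alpha$ contains a non-constant $k$-term progression whenever $\log N'\geq a_{k}(2+\log(1/\alpha))^{a_{k}}$.

Take $N'=\lfloor N/M\rfloor$, and apply the standard device of intersecting random translates. For each $t\in F$ choose $x_{t}\in(-N,N]$ uniformly and independently, and let
\begin{equation*}
A'=\{n\in[N']:x_{t}+tn\in A\text{ for all }t\in F\}.
\end{equation*}
The expected density of $A'$ is at least $(\delta/2)^{|F|}$. So for some choice of the $x_{t}$, the set $A'$ contains a $k$-term progression, with common difference $d\in\N$ say. Pick $t\in F$ with $td\in S$. The map $n\mapsto x_{t}+tn$ sends this progression into $A$, as required. For the last assertion take $A=S\cap[N]$, which has density at least $1/(2M|F|)$ by \cite[Lemma 3.1]{Chapman}.
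\end{proof}

\section{Boxes and Refinements}\label{secBox}

It is convenient to give a generalised progression its own coordinates, because bracket polynomials then become ordinary polynomials.

\begin{definition}[Boxes and refinements]
A \emph{box} of dimension $n$ is a set $P=\{x\in\Z^{n}:|x_{i}|\leq N_{i}\text{ for all }i\}$, whose \emph{sides} $N_{i}$ are non-negative integers. For $0<\tau\leq1$, the box $P(\tau)$ has sides $\lfloor\tau N_{i}\rfloor$. A \emph{refinement} of $P$ is a box $P'\subset\Z^{n'}$ together with a homomorphism $p:\Z^{n'}\to\Z^{n}$ which maps $P'$ injectively into $P$. Its \emph{cost} is $\log(|P|/|P'|)$.
\end{definition}

We usually omit $p$ from the notation. Thus functions and forms on $\Z^{n}$ are also regarded as defined on $\Z^{n'}$, and $x+y$ means $x+p(y)$ when $x\in\Z^{n}$ and $y\in\Z^{n'}$.

The following facts are immediate. The box $P(\tau)$ is a refinement of cost at most $n\log(3/\tau)$, and $|P+P(\tau)|\leq(1+\tau)^{n}|P|$. If $P'$ refines $P$ and $\tau\leq1/2$, then $P'(\tau)$ refines $P(2\tau)$. If $y\in P(\tau)$, then
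\begin{equation}\label{eqnShift}
\left|\E_{x\in P}f(x+y)-\E_{x\in P}f(x)\right|\leq n\tau\lVert f\rVert_{\infty}.
\end{equation}
Hence, if $P'$ refines $P(\tau)$, a real function has mean at least $\E_{P}f-n\tau\lVert f\rVert_{\infty}$ on some translate of $P'$. We refer to this as \emph{averaging}.

For $\xi\in\T^{n}$ put $\lVert\xi\rVert_{P}=\max_{i}N_{i}\lVert\xi_{i}\rVert$. Then
\begin{equation}\label{eqnDual}
\max_{x\in P}\lVert\xi\cdot x\rVert\leq n\lVert\xi\rVert_{P},\qquad
\lVert\xi\rVert_{P(\tau)}\leq\tau\lVert\xi\rVert_{P},\qquad
|\E_{x\in P}e(\xi\cdot x)|\leq\frac{1}{4\lVert\xi\rVert_{P}}.
\end{equation}

From now on a \emph{torus} means a quotient $G=\R^{m}/\Gamma$ with its Euclidean metric, where every non-zero vector of the lattice $\Gamma$ has length at least $1$. Its \emph{volume} is the covolume of $\Gamma$, and its characters are the vectors $\lambda$ of the dual lattice. We allow $m=0$, in which case the volume is $1$.

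We need local forms of five standard results. They are proved in Appendix \ref{secApp}. In each of them, $P$ is a box of dimension $n$, $K\geq2$ and $0<\rho\leq1/4$.

\begin{lemma}[Bohr refinements]\label{lemBohr}
Let $\ell$ be a homomorphism from $\Z^{n}$ to a torus of dimension $m$ and volume $V$. Then $P$ has a refinement of dimension at most $n+m$ and cost $(n+m+\log((1+V)/\rho))^{O(1)}$ on which $\lVert\ell\rVert\leq\rho$.
\end{lemma}

\begin{lemma}[Biased bilinear forms]\label{lemWeyl}
Let $\beta:\Z^{n}\times\Z^{n}\to\T$ be bilinear. Suppose that $|\E_{x,y\in P}\,b(x)b'(y)e(\beta(x,y))|\geq1/K$ for some $1$-bounded functions $b,b'$. Then $P$ has a refinement of dimension $n$ and cost $(n+\log(K/\rho))^{O(1)}$, whose basis vectors $e_{i}$ and sides $N_{i}'$ satisfy $N_{i}'N_{j}'\lVert\beta(e_{i},e_{j})\rVert\leq\rho$ for all $i,j$.
\end{lemma}

\begin{lemma}[Local Chang lemma]\label{lemChang}
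Let $0<\eps\leq1/2$, and let $\gamma$ be supported on $P$ with $\sum|\gamma|\leq1$ and $|\gamma|\leq K/|P|$. Then $P$ has a refinement $P'$, of dimension at most $n+O(\eps^{-2}\log(K/\eps))$ and cost $(n+\eps^{-1}+\log(K/\rho))^{O(1)}$, such that $\lVert\xi\cdot y\rVert\leq\rho$ whenever $y\in P'$ and $|\hat{\gamma}(\xi)|\geq\eps$.
\end{lemma}

\begin{lemma}[Local Bogolyubov lemma]\label{lemBog}
If $S$ has density at least $1/K$ in a translate of $P$, then $2S-2S$ contains a refinement of $P$ of dimension at most $n+(\log2K)^{O(1)}$ and cost $(n+\log2K)^{O(1)}$.
\end{lemma}

\begin{lemma}[Approximate homomorphisms]\label{lemHU}
Let $\theta\leq1/10$. Suppose that $\psi:P\to\T$ satisfies $\lVert\psi(x+y)-\psi(x)-\psi(y)\rVert\leq\theta$ whenever $x,y,x+y\in P$. Then $\psi$ agrees on $P$ with a homomorphism $\Z^{n}\to\T$, up to an error of $O(n\theta)$.
\end{lemma}

These lemmas lead to the following result, which is stage (ii) of the outline and is proved in \S\ref{secLin}. It is essential that neither the increase in dimension nor the density of $A'$ depends on $n$.

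\begin{proposition}[Linearising frequencies]\label{propLin}
Let $K\geq2$ and $0<\rho\leq1/4$. Let $Z\subseteq P$ be boxes in $\Z^{n}$, and let $u,h:\Z^{n}\to\C$ be $1$-bounded. Suppose that $A\subseteq P$ has density at least $1/K$, and that $\phi:A\to\T^{n}$ satisfies
\begin{equation}\label{eqnLinHyp}
\left|\E_{z\in Z}\,u(z)h(a+z)e(\phi(a)\cdot z)\right|\geq1/K\qquad(a\in A).
\end{equation}
Then $Z$ has a refinement $P'\subset\Z^{n'}$, with $n'\leq n+(\log2K)^{O(1)}$ and cost $(n+\log(K/\rho))^{O(1)}$, for which the following holds. There are a quadratic form $Q':\Z^{n'}\to\T$ with polar form $\beta'$, a frequency $\xi\in\T^{n'}$, a point $a_{1}\in\Z^{n}$, and a set $A'\subseteq P'$ of density at least $K^{-O(1)}$, such that $a_{1}+A'\subseteq A$ and
\begin{equation}\label{eqnLinConc}
\lVert\phi(a_{1}+y)\cdot z-\beta'(y,z)-\xi\cdot z\rVert\leq\rho\qquad(y\in A',\ z\in P').
\end{equation}
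\end{proposition}

\section{A Density Increment Strategy on Quadratic Cells}\label{secInc}

Fix a colouring $[N]=\cC_{1}\cup\cdots\cup\cC_{r}$, and put $\eta=e^{-r}$. We use two large absolute constants $C_{1}$ and $C_{0}$, chosen in that order. Adding empty colour classes if necessary, we may assume that $r$ is large in terms of both.

\begin{definition}[Frames]
A \emph{frame} $(P,G,Q)$ consists of a refinement $P\subset\Z^{n}$ of $\{-N,\dots,N\}$, with homomorphism $\pi:\Z^{n}\to\Z$, a torus $G$ of dimension $m$ and volume $V$, and a quadratic form $Q:\Z^{n}\to G$. We write $\beta$ for the polar form of $Q$, and set
\begin{equation*}
L=r+m+\log(1+V),\qquad D=L+n.
\end{equation*}
The frame has \emph{high rank} if, for all characters $\lambda$ with $0<|\lambda|\leq\eta^{-9}$ and all $1$-bounded functions $b,b'$,
\begin{equation*}
\left|\E_{x,y\in P}\,b(x)b'(y)e(\lambda\cdot\beta(x,y))\right|\leq\exp(-D^{C_{0}}).
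\end{equation*}
\end{definition}

Exponents hidden in the notation $L^{O(1)}$ depend on neither $C_{0}$ nor $C_{1}$. Those hidden in $D^{O(1)}$ may depend on $C_{1}$, but not on $C_{0}$.

\begin{definition}[Cells]
A positive function on a torus is \emph{$\sigma$-smooth} if its logarithm is $\sigma$-Lipschitz. A \emph{cell} of a frame consists of an integer $a$ and a weight $w(x)=F(Q(x)+\ell(x))$, where $\ell:\Z^{n}\to G$ is a homomorphism and $F$ is a $1$-smooth function on $G$ with $\int F=1$. The \emph{density} of $\cC\subseteq\Z$ on the cell is
\begin{equation*}
\E_{x\in P}1_{\cC}(a+\pi x)w(x)\big/\E_{x\in P}w(x),
\end{equation*}
and $\delta(\cC)$ denotes the supremum of these densities over all cells. We say that $\cC$ has \emph{surplus $\sigma$ over $\alpha$} on the frame if some cell satisfies
\begin{equation*}
\E_{x\in P}\left(1_{\cC}(a+\pi x)-\alpha\right)w(x)\geq\sigma.
\end{equation*}
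\end{definition}

A ball of radius $\eta^{4}$ in $G$ has Haar measure at least $\exp(-L^{O(1)})$. It follows that, for $k\leq3$, every $\eta^{-4}$-smooth function $\Phi$ on $G^{k}$ satisfies
\begin{equation}\label{eqnSup}
\textstyle\lVert\Phi\rVert_{\infty}\leq\exp(L^{O(1)})\int\Phi.
\end{equation}

The iteration alternates between the next two results.

\begin{theorem}[Density increment]\label{thmInc}
Let $(P,G,Q)$ be a frame of high rank with $D\leq e^{\sqrt{r}}$ and $|P|\geq\exp(D^{C_{0}})$. Then one of the following holds.
\begin{enumerate}[\upshape(I)]
\item There are at least $\exp(-D^{O(1)})|P|^{2}$ pairs $(x,d)$ for which (\ref{eqnBrauer}) is monochromatic.
\item There are $\alpha_{1},\dots,\alpha_{r}\in[-1,2]$ with $\sum_{i}\alpha_{i}\geq\sum_{i}\delta(\cC_{i})+r^{-21}$, and a frame with
\begin{equation*}
m^{*}=m+1,\quad V^{*}=\eta^{-4(m+1)}V,\quad n^{*}\leq n+L^{O(1)},\quad|P^{*}|\geq e^{-D^{O(1)}}|P|,
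\end{equation*}
on which each $\cC_{i}$ has surplus $\eta$ over $\alpha_{i}$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Rank reduction]\label{lemRank}
Suppose that $(P,G,Q)$ does not have high rank, and that each $\cC_{i}$ has surplus $\sigma\in(0,1/2]$ over $\alpha_{i}\in[-1,2]$. Then there is a frame with
\begin{equation*}
m^{*}=m-1,\quad V^{*}\leq\eta^{-9}V,\quad n^{*}\leq n+r,\quad\log\frac{|P|}{|P^{*}|}\leq\left(D^{C_{0}}+\log\frac{1}{\sigma}\right)^{O(1)},
\end{equation*}
on which each $\cC_{i}$ has surplus $\sigma\exp(-L^{O(1)})$ over $\alpha_{i}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmMain} given Theorem \ref{thmInc} and Lemma \ref{lemRank}]
Start with $P=\{-N,\dots,N\}$ and $m=0$. A frame with $m=0$ vacuously has high rank. In each round we apply Theorem \ref{thmInc}. In case (I) we stop. In case (II) we apply Lemma \ref{lemRank} repeatedly, until the frame has high rank again.

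A positive surplus over $\alpha_{i}$ implies $\delta(\cC_{i})\geq\alpha_{i}$. Thus each completed round increases $\sum_{i}\delta(\cC_{i})$ by at least $r^{-21}$, and at most $r^{22}$ rounds are completed. Each application of Lemma \ref{lemRank} lowers $m$, so it is applied no more often than Theorem \ref{thmInc}. We now read off the following bounds in turn, each valid throughout the process:
\begin{equation*}
m\leq r^{O(1)},\qquad\log V\leq r^{O(1)},\qquad L\leq r^{O(1)},\qquad n\leq r^{O(1)},\qquad D\leq r^{O(1)}.
\end{equation*}
Every surplus which occurs is therefore at least $\exp(-r^{O(1)})$, and so $|P|\geq N\exp(-r^{O(C_{0})})$ throughout. If $N\geq\exp(r^{C})$ with $C$ large, these bounds show inductively that the hypotheses of Theorem \ref{thmInc} hold in every round. The process must end in case (I), which proves the theorem.
\end{proof}

\subsection{Rank Reduction}

\begin{proof}[Proof of Lemma \ref{lemRank}]
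Let $\lambda$ witness the failure of high rank, and write $\lambda=k\lambda_{0}$ with $k\in\N$ and $\lambda_{0}$ primitive. The kernel $G^{*}$ of $\lambda_{0}$ is a torus of dimension $m-1$, with lattice $\Gamma\cap\lambda_{0}^{\perp}$ and volume $V^{*}=|\lambda_{0}|V\leq\eta^{-9}V$. This lattice is $1$-separated, so $V^{*}\geq\exp(-L^{O(1)})$. Consequently $k$, and the length of $v=\lambda_{0}/|\lambda_{0}|^{2}$, are at most $\exp(L^{O(1)})$. Let $\rho=\sigma\exp(-D^{C})$, with $C$ large.

Apply Lemma \ref{lemWeyl} to $\lambda\cdot\beta$. Shrink the resulting box by the factor $\rho/2k$, and multiply its homomorphism by $2k$. This gives a refinement $P'$ of $P(2\rho)$. In its coordinates, each coefficient of $\lambda_{0}\cdot Q$ is $2k$ or $4k$ times one of the numbers $\lambda\cdot\beta(e_{i},e_{j})$ controlled by Lemma \ref{lemWeyl}. Hence $\lambda_{0}\cdot Q$ lifts to a real quadratic form $\tilde{Q}$ with $|\tilde{Q}|\leq n^{2}\rho$ on $P'$. The form $Q^{*}=Q-\tilde{Q}v$ takes values in $G^{*}$.

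For each $i$, average over translates of $P'$, and then replace $Q$ by $Q^{*}$. By (\ref{eqnSup}) and smoothness, $\cC_{i}$ retains surplus $\sigma/2$ on a translate of $P'$, with respect to a weight of the form
\begin{equation*}
F_{i}(Q^{*}(y)+\ell_{i}(y)+c_{i}).
\end{equation*}
By Lemma \ref{lemBohr}, $P'(\rho)$ has a refinement $P^{*}$ of dimension at most $n+r$ on which $\lVert\lambda_{0}\cdot\ell_{i}\rVert\leq\rho$ for all $i$. Average again, over translates of $P^{*}$. This changes $\ell_{i}$ only by a homomorphism with values in $G^{*}$, so $\lambda_{0}\cdot\ell_{i}$ is unaffected.

If $\lVert j\theta\rVert\leq\rho$ for $1\leq j\leq J$, then $\lVert\theta\rVert\leq\rho/J$. Therefore $\lambda_{0}\cdot\ell_{i}$ lifts to a real linear form $\tilde{\ell}_{i}$ of size at most $(n+r)\rho$ on $P^{*}$. Replace $\ell_{i}$ by $\ell_{i}-\tilde{\ell}_{i}v$, which takes values in $G^{*}$. The surplus is still at least $\sigma/4$. Finally, the restriction of $F_{i}(\cdot+c_{i})$ to $G^{*}$ is $1$-smooth, and by (\ref{eqnSup}) its integral is at most $\exp(L^{O(1)})$. Dividing by this integral gives the required cell.
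\end{proof}

\subsection{Equidistribution}

Until the end of \S\ref{secInv}, we fix a frame satisfying the hypotheses of Theorem \ref{thmInc}. Call a quantity \emph{tame} if it is at most $\exp(D^{O(1)})$, and \emph{negligible} if its size is at most $\exp(-D^{C_{0}-O(1)})$. The square root of a negligible quantity is negligible, as is its product with a tame one. Since $D\leq e^{\sqrt{r}}$, the number $\exp(-1/\eta)$ is negligible. A \emph{large box} is a refinement of $P$ whose dimension and cost are at most $D^{O(1)}$.

\begin{lemma}[Fourier expansion]\label{lemFourier}
Let $k\leq3$, and let $\Phi$ be an $\eta^{-4}$-smooth function on $G^{k}$ with $\int\Phi=1$. Then $\Phi=(1+O(\eta))\tilde{\Phi}+O(e^{-1/\eta})$ pointwise, where
\begin{equation*}
\tilde{\Phi}(v)=1+\sum_{0<|\lambda|\leq\eta^{-8}}c_{\lambda}e(\lambda\cdot v)
\end{equation*}
is real and $|c_{\lambda}|\leq1$. The sum has at most $\exp(L^{O(1)})$ terms.
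\end{lemma}
\begin{proof}
As $\Gamma$ is $1$-separated, Poisson summation gives, for $\eta^{8}\leq s\leq1$,
\begin{equation*}
\sum_{\lambda}e^{-\pi s^{2}|\lambda|^{2}}=V^{k}s^{-km}\sum_{\gamma\in\Gamma^{k}}e^{-\pi|\gamma|^{2}/s^{2}}\leq\exp(L^{O(1)}).
\end{equation*}
Taking $s=\eta^{8}$ bounds the number of terms. Now convolve $\Phi$ with the Gaussian whose Fourier coefficients are $\exp(-\pi\eta^{12}|\lambda|^{2})$. By smoothness, this multiplies $\Phi$ pointwise by $1+O(\eta^{2}\sqrt{m})=1+O(\eta)$. The case $s=\eta^{6}/\sqrt{2}$ shows that the frequencies $|\lambda|>\eta^{-8}$ contribute $O(e^{-1/\eta})$ to the convolution.
\end{proof}

\begin{lemma}[Equidistribution]\label{lemEqui}
Let $B,B',B''$ be large boxes.
\begin{enumerate}[\upshape(a)]
\item Let $0<|\lambda|\leq\eta^{-9}$. For all $1$-bounded $b,b'$ and all frequencies $\xi$, the averages
\begin{equation*}
\E_{y\in B}\E_{y'\in B'}\,b(y)b'(y')e(\lambda\cdot\beta(y,y'))\quad\text{and}\quad\E_{y\in B}\,e(\lambda\cdot Q(y)+\xi\cdot y)
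\end{equation*}
are negligible.
\item Let $\ell$ be a homomorphism into $G^{3}$. For all but a negligible proportion of $(y_{1},y_{2})\in B'\times B''$, every $\eta^{-4}$-smooth function $\Phi$ on $G^{3}$ satisfies
\begin{equation*}
\textstyle\E_{y\in B}\,\Phi\big((Q(y),\beta(y_{1},y),\beta(y_{2},y))+\ell(y)\big)=(1+O(\eta))\int\Phi.
\end{equation*}
If $\Phi$ depends only on its first argument, there are no exceptional pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
Extending $b$ and $b'$ by zero bounds the first average by $\exp(-D^{C_{0}})|P|^{2}/|B||B'|$. In the second, replace $y$ by $y+y'$ and average over $y'\in B(\tau')$, where $\tau'=\exp(-D^{C_{0}}/4\dim B)$. The error from (\ref{eqnShift}) is negligible. What remains is an average of the first kind over $B\times B(\tau')$, to which the same bound applies.

For (b), consider a non-zero character $(\lambda_{0},\lambda_{1},\lambda_{2})$ of $G^{3}$ of length at most $\eta^{-8}$, and take its average over $y$ at the given argument. If $\lambda_{1}=\lambda_{2}=0$, this is negligible by (a). If $\lambda_{1}\neq0$, then for each $y_{2}$ the mean over $y_{1}$ of its modulus is an average of the first kind in (a), and so is negligible. The case $\lambda_{2}\neq0$ is the same. By Markov's inequality, all of these averages are negligible outside a negligible proportion of pairs. Now apply Lemma \ref{lemFourier}.
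\end{proof}

The next lemma is the source of bounds which do not depend on the sparsity of a cell.

\begin{lemma}[Restriction estimate]\label{lemRes}
Let $B$ be a large box. For $i=1,2$, let $\nu_{i}=\Phi_{i}(Q+\ell_{i})$, where $\ell_{i}$ is a homomorphism and $\Phi_{i}$ is $\eta^{-4}$-smooth with integral $1$, and let $u_{i}$ be supported on $B$ with $\lVert u_{i}\rVert_{\infty}$ tame. If $\gamma$ is finitely supported and $|B|\sum|\gamma|^{2}$ is tame, then
\begin{equation*}
\Big|\E_{y\in B}\sum_{z}u_{1}(y)u_{2}(y+z)\gamma(z)\Big|\leq2\lVert\hat{\gamma}\rVert_{\infty}\prod_{i=1}^{2}\left(\E_{B}\frac{|u_{i}|^{2}}{\nu_{i}}\right)^{1/2}+\eta.
\end{equation*}
\end{lemma}
\begin{proof}
The left side is at most $|B|^{-1}\int|\hat{u}_{1}(-\xi)\hat{u}_{2}(\xi)\hat{\gamma}(-\xi)|\,d\xi$. Put $t=\eta/(1+\lVert u_{1}\rVert_{\infty}\lVert u_{2}\rVert_{\infty})$, and let $\Sigma$ be the set of $\xi$ with $\max_{\pm}|\hat{\gamma}(\pm\xi)|\geq t$. By Parseval's identity, the complement of $\Sigma$ contributes at most $\eta$, and $|B|\operatorname{meas}(\Sigma)$ is tame. It therefore suffices to prove that
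\begin{equation*}
\int_{\Sigma}|\hat{u}_{i}|^{2}\leq(1+O(\eta))\sum_{B}|u_{i}|^{2}/\nu_{i}.
\end{equation*}
By duality and the Cauchy--Schwarz inequality, this follows if $\sum_{B}\nu_{i}|v|^{2}\leq1+O(\eta)$ whenever $\sum|v|^{2}=1$ and $\hat{v}$ is supported on $\Sigma$.

Expand $\Phi_{i}$ by Lemma \ref{lemFourier}. The constant term contributes at most $1$. The function $|v|^{2}$ is a superposition of characters of total mass at most $\lVert\hat{v}\rVert_{1}^{2}\leq\operatorname{meas}(\Sigma)$. So, by Lemma \ref{lemEqui}(a), every other term makes a negligible contribution.
\end{proof}

\subsection{Counting Brauer Configurations}

Put $\tau=\exp(-D^{C_{1}})$, $P_{1}=P(\tau)$ and $P_{2}=P_{1}(\tau)$. All the weights below are bounded by $\exp(L^{O(1)})$, and all the boxes have dimension at most $n+L^{O(1)}$. We choose $C_{1}$ so large that every use of (\ref{eqnShift}) with a dilation factor $O(\tau)$ incurs an error $O(\eta)$. We write $X\approx Y$ to mean $X-Y=O(\sqrt{\eta})$.

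For $j=1,2,3$, let $\kappa_{j}(v)$ be the multiple of $\exp(-\lVert v\rVert/\eta^{j})$ which has integral $1$ over $G$. It is $\eta^{-j}$-smooth. Along each ray in the Voronoi cell of $\Gamma$, it induces a truncated gamma distribution. Hence, for each fixed $C$,
\begin{equation}\label{eqnMoment}
1\leq\int\kappa_{j}(v)\exp\left(C\lVert v\rVert/\eta^{j-1}\right)dv\leq(1-C\eta)^{-m}\approx1.
\end{equation}
We also need the function
\begin{equation*}
H(v)=\int\kappa_{2}(v')\kappa_{2}(2v'-v)\,dv'.
\end{equation*}
This is the density of $2v'-v''$, where $v'$ and $v''$ are independent with density $\kappa_{2}$. It is even and $\eta^{-2}$-smooth, and the integral in (\ref{eqnMoment}) with $j=2$ remains $\approx1$ when $\kappa_{2}$ is replaced by $H$.

Fix a weight $w=F\circ q$ of a cell, where $q=Q+\ell$. Write
\begin{equation*}
\partial_{x}y=\beta(x,y)+\ell(y),\qquad t_{x}(z)=\partial_{x}z+2Q(z),\qquad W_{x}(z)=\kappa_{3}(Q(z))\kappa_{3}(t_{x}(z)).
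\end{equation*}
Thus $q(x+y)=q(x)+\partial_{x}y+Q(y)$ and $q(x+2z)=q(x)+2t_{x}(z)$. The counting functional is
\begin{equation*}
\Lambda(f_{0},f_{1},f_{2};g)=\E_{x\in P}\E_{d\in P_{1}}\,\omega(x,d)f_{0}(x)f_{1}(x+d)f_{2}(x+2d)g(d),
\end{equation*}
where $\omega(x,d)=w(x)\kappa_{1}(\partial_{x}d)H(Q(d))$.

\begin{lemma}[Changes of variable]\label{lemChange}
Let $f_{0},f_{1},f_{2},g:\Z^{n}\to[-1,1]$, and let $x,d,z$ range over $P,P_{1},P_{2}$ respectively. Then
\begin{enumerate}[\upshape(a)]
\item $\Lambda(1,1,1;g)\approx\E_{d}H(Q(d))g(d)$;
\item $\Lambda(1,f_{1},f_{2};g)\approx\Lambda(f_{1},f_{2},1;g)$;
\item $\E_{x,z}\,w(x)W_{x}(z)f_{0}(x+2z)\approx\E_{x}\,w(x)f_{0}(x)$;
\item $\Lambda(f_{0},f_{1},f_{2};g)\approx\E_{x,d,z}\,\Omega\cdot f_{0}(x+2z)f_{1}(x+d)f_{2}(x+2d-2z)g(d-2z)$, where
\begin{equation*}
\Omega=w(x)\sqrt{\kappa_{1}(\partial_{x}d)\kappa_{1}(\partial_{x}(d-z))}\,\kappa_{2}(Q(d))\kappa_{2}(Q(d-z))W_{x}(z).
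\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
We evaluate averages of smooth weights by applying Lemma \ref{lemEqui}(b) to $z$, then $x$, then $d$. Exceptional values make a negligible contribution, by (\ref{eqnSup}). In particular, averaging over $x$ gives (a).

For (b), replace $x$ by $x-d$. The weight becomes
\begin{equation*}
F(q(x)-\partial_{x}d+Q(d))\,\kappa_{1}(\partial_{x}d-2Q(d))\,H(Q(d)).
\end{equation*}
By smoothness this equals $\omega e^{O(\Delta)}$, where $\Delta=\lVert\partial_{x}d\rVert+\lVert Q(d)\rVert/\eta$. Its $L^{1}$ distance from $\omega$ is thus at most $\E\,\omega e^{C\Delta}-\E\,\omega$, which is $\approx0$ by (\ref{eqnMoment}).

For (c), replace $x$ by $x-2z$. With $t'=\partial_{x}z-2Q(z)$, the weight becomes $F(q(x)-2t')\kappa_{3}(Q(z))\kappa_{3}(t')$. As in (b), we may replace its first factor by $w(x)$. Now average over $z$.

For (d), consider the weight
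\begin{equation*}
\Omega'=w(x)\kappa_{1}(\partial_{x}d)\,\kappa_{2}(Q(d+z))\,\kappa_{2}(2Q(d+z)-Q(d))\,\kappa_{3}(Q(z))\,\kappa_{3}(\partial_{x}z-2Q(z)).
\end{equation*}
For fixed $x$ and $d$, the triple $(Q(z),\partial_{x}z-2Q(z),Q(d+z))$ is the image of $(Q(z),\partial_{x}z,\beta(d,z))$ under a measure-preserving affine map of $G^{3}$. So $\E_{z}\Omega'=(1+O(\eta))\omega(x,d)$ for non-exceptional $(x,d)$, and we may replace $\omega$ by $\Omega'$ in the definition of $\Lambda$. Next replace $(x,d)$ by $(x+2z,d-2z)$. In the new variables, write
\begin{equation*}
v=\partial_{x}d,\quad U=Q(d),\quad U'=Q(d-z),\quad s=Q(z),\quad t=t_{x}(z).
\end{equation*}
Since $\beta(d,z)=U-U'+s$, we find that
\begin{align*}
\Omega'&=F(q(x)+2t)\,\kappa_{1}(v-2t+2U-2U'-2s)\,\kappa_{2}(U')\kappa_{2}(U-2s)\,\kappa_{3}(s)\kappa_{3}(t),\\
\Omega&=F(q(x))\sqrt{\kappa_{1}(v)\kappa_{1}(v-t+2s)}\,\kappa_{2}(U')\kappa_{2}(U)\,\kappa_{3}(s)\kappa_{3}(t).
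\end{align*}
Both have the form $\Omega''e^{O(\Delta)}$, where
\begin{equation*}
\Omega''=F(q(x))\kappa_{1}(v)\kappa_{2}(U')\kappa_{2}(U)\kappa_{3}(s)\kappa_{3}(t),\quad\Delta=\frac{\lVert U\rVert+\lVert U'\rVert}{\eta}+\frac{\lVert s\rVert+\lVert t\rVert}{\eta^{2}}.
\end{equation*}
Hence $\E|\Omega-\Omega'|\leq2\E\,\Omega''e^{C\Delta}-2\E\,\Omega''\approx0$, again by (\ref{eqnMoment}).
\end{proof}

We can now state the inverse theorem, which is proved in \S\ref{secInv}.

\begin{proposition}[Relative inverse theorem]\label{propInverse}
Let $\eps=r^{-5}$. Suppose that $f,f_{1},f_{2},g:\Z^{n}\to[-1,1]$ satisfy $\E_{P}fw=0$ and $|\Lambda(f,f_{1},f_{2};g)|\geq\eps$. Then there are a large box $B^{*}$ refining $P_{2}$, of dimension at most $n+L^{O(1)}$, a $\T$-valued quadratic form $Q'$ on $B^{*}$, and a point $x_{1}\in\Z^{n}$, such that
\begin{equation}\label{eqnInvConc}
\E_{y\in B^{*}}\left(f(x_{1}+2y)-c\eps^{4}\right)F^{*}\big((Q(y),Q'(y))+\ell^{*}(y)\big)\geq\eta
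\end{equation}
for some homomorphism $\ell^{*}$ and some $\eta^{-4}$-smooth function $F^{*}$ on $G\times\T$ with integral $1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmInc} given Proposition \ref{propInverse}]
The weight $H(Q(d))$ on $P_{1}$ is even and has mean $\approx1$. The point $d=0$ contributes at most $\eta$ to this mean, since $|P|\geq\exp(D^{C_{0}})$. Every other $d$ has $\pi d\in\pm[N]$. So there is a colour $j$ such that $g=1_{\cC_{j}}\circ\pi$ satisfies
\begin{equation}\label{eqnPopular}
\E_{d\in P_{1}}H(Q(d))g(d)\geq1/(3r).
\end{equation}

In case (II), the new torus $G^{*}$ will be $G\times\T$ with its metric multiplied by $\eta^{-4}$. This has the stated volume, and it turns $\eta^{-4}$-smooth functions into $1$-smooth ones. The new form will be $Q^{*}=(Q,Q')$, and the new homomorphism will be $k\pi$ for some $k\in\{1,2\}$.

Suppose first that $\delta(\cC_{j})\leq1/(8r)$. Take $P^{*}=P_{1}$, $Q'=0$ and $k=1$. By (\ref{eqnPopular}), $\cC_{j}$ has surplus $\eta$ over $\alpha_{j}=1/(4r)$ on the new frame.

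Otherwise, choose a cell $(a,w)$ on which $\cC_{j}$ has density $\alpha\geq\delta(\cC_{j})-\eta\geq1/(9r)$. Put $\varphi(x)=1_{\cC_{j}}(a+\pi x)$ and $f=\varphi-\alpha$. Two applications of Lemma \ref{lemChange}(b) give
\begin{equation*}
\Lambda(\varphi,\varphi,\varphi;g)\approx\Lambda(f,\varphi,\varphi;g)+\alpha\Lambda(f,\varphi,1;g)+\alpha^{2}\Lambda(f,1,1;g)+\alpha^{3}\Lambda(1,1,1;g).
\end{equation*}
The last term is at least $5\eps$, by (\ref{eqnPopular}) and Lemma \ref{lemChange}(a). If the other three values of $\Lambda$ on the right have modulus less than $\eps$, then $\Lambda(\varphi,\varphi,\varphi;g)\geq\eps$. Since $\omega\leq\exp(L^{O(1)})$ and $\pi$ is injective on $P$, we are then in case (I). If not, apply Proposition \ref{propInverse}, and take $P^{*}=B^{*}$ and $k=2$. Then $\cC_{j}$ has surplus $\eta$ over $\alpha_{j}=\alpha+cr^{-20}$ on the new frame.

It remains to treat the colours $i\neq j$. Every cell has mean weight $1+O(\eta)$, so $\cC_{i}$ has surplus $2\eta$ over $\alpha_{i}=\delta(\cC_{i})-5\eta$ on some old cell, with weight $F_{i}(Q+\ell_{i})$. By averaging, it has surplus $\eta$ on a translate of $k\cdot P^{*}$. On that translate the weight can be written as $F_{i}(k^{2}(Q(y)+\ell'(y))+c')$, because $G$ is divisible. This is a cell of the new frame. In both cases $\sum_{i}\alpha_{i}\geq\sum_{i}\delta(\cC_{i})+r^{-21}$.
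\end{proof}

\section{The Relative Inverse Theorem}\label{secInv}

In this section we prove Proposition \ref{propInverse}, assuming Proposition \ref{propLin}.

\subsection{Large Fourier Coefficients of Derivatives}

Start from Lemma \ref{lemChange}(d). Apply the Cauchy--Schwarz inequality in $(d,z)$, with respect to the weight $\kappa_{2}(Q(d))\kappa_{2}(Q(d-z))\kappa_{3}(Q(z))$, which has mean $\approx1$. This removes $g$ and duplicates $x$, giving
\begin{equation}\label{eqnCS}
\eps^{2}/2\leq\E_{x,x'\in P}\,w(x)w(x')\,\E_{d\in P_{1}}\sum_{z}u_{1}(d)u_{2}(d-z)\gamma_{x,x'}(z).
\end{equation}
Here, with $J(d)=\kappa_{1}(\partial_{x}d)\kappa_{1}(\partial_{x'}d)$, we have written
\begin{align*}
u_{i}(d)&=\kappa_{2}(Q(d))\sqrt{J(d)}\,f_{i}(x+id)f_{i}(x'+id),\\
\gamma_{x,x'}(z)&=\mu_{P_{2}}(z)W_{x'}(z)\kappa_{3}(t_{x}(z))f(x+2z)f(x'+2z).
\end{align*}
By Lemma \ref{lemEqui}(b), for all but a negligible proportion of pairs $(x,x')$ we have
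\begin{equation}\label{eqnRegular}
\E_{d\in P_{1}}\kappa_{2}(Q(d))J(d)\leq2,\qquad\E_{z\in P_{2}}W_{x'}(z)\kappa_{3}(t_{x}(z))\leq2.
\end{equation}
For such a pair, restrict $u_{1},u_{2}$ to $P_{1}$, at a cost of $O(\eta)$, and apply Lemma \ref{lemRes} with $\nu_{1}=\nu_{2}=\kappa_{2}\circ Q$. The inner average in (\ref{eqnCS}) is then at most $4\lVert\hat{\gamma}_{x,x'}\rVert_{\infty}+O(\eta)$, and $\lVert\hat{\gamma}_{x,x'}\rVert_{\infty}\leq2$.

Call $(x,x')$ \emph{good} if it satisfies (\ref{eqnRegular}) and $\lVert\hat{\gamma}_{x,x'}\rVert_{\infty}\geq\eps^{2}/20$. We have shown that the good pairs have measure $\gg\eps^{2}$ with respect to $w(x)w(x')$. Call $x'$ \emph{typical} if $\E_{z\in P_{2}}W_{x'}(z)=1+O(\eta)$, which fails for only a negligible proportion of $x'$. There is thus a set $X$ of typical points with
\begin{equation}\label{eqnX}
\E_{P}\,w1_{X}\gg\eps^{2},
\end{equation}
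such that for each $x'\in X$ the pair $(x,x')$ is good for a set of $x$ of $w$-measure $\gg\eps^{2}$. By (\ref{eqnSup}), this set has density at least $\exp(-L^{O(1)})$ in $P$.

\subsection{Linearisation}

Fix $x'\in X$. By averaging, there is an $x_{0}$ such that $(x_{0}+2a,x')$ is good for a proportion $\exp(-L^{O(1)})$ of all $a\in P_{1}$. Put $q_{1}(y)=2Q(y)+\partial_{x_{0}}y$, so that
\begin{equation*}
t_{x_{0}+2a}(z)=q_{1}(a+z)-q_{1}(a).
\end{equation*}
The torus $G$ is covered by $\exp(L^{O(1)})$ balls of radius $\eta^{4}$. We may therefore pass to a set $A$ of these $a$, still of density $\exp(-L^{O(1)})$, on which $q_{1}(a)$ is within $\eta^{4}$ of a fixed point $v_{0}$. Define
\begin{equation*}
\nu(y)=\kappa_{3}(q_{1}(y)-v_{0}),\qquad h(y)=\nu(y)f(x_{0}+2y),\qquad u(z)=W_{x'}(z)f(x'+2z).
\end{equation*}
For $a\in A$ we have $\kappa_{3}(t_{x_{0}+2a}(z))=(1+O(\eta))\nu(a+z)$. So there is a frequency $\phi(a)$ with
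\begin{equation}\label{eqnPointwise}
\left|\E_{z\in P_{2}}u(z)h(a+z)e(\phi(a)\cdot z)\right|\geq\eps^{2}/30\qquad(a\in A).
\end{equation}

Divide $u$ and $h$ by their suprema, and apply Proposition \ref{propLin} to the boxes $P_{2}\subseteq P_{1}$. We may take $K=\exp(L^{O(1)})$, and $\rho=\exp(-L^{O(1)})$ so small that $\rho\lVert u\rVert_{\infty}\lVert h\rVert_{\infty}\leq\eta$. This provides $P',Q',\beta',\xi,a_{1}$ and $A'$.

By Lemma \ref{lemBohr}, $P'(\tau)$ has a refinement $B$ on which $\lVert\partial_{x'}y\rVert\leq\eta^{4}$. It is a large box of dimension at most $n+L^{O(1)}$. By averaging, $A'$ has density $\exp(-L^{O(1)})$ on some translate $y_{0}+B(\tau)$. Absorb $y_{0}$ into $a_{1}$, and $\beta'(y_{0},\cdot)$ into $\xi$. We may then assume that $A'$ is a subset of $B(\tau)$ of this density, and that (\ref{eqnLinConc}) holds for $y\in A'$ and $z\in B$.

Now return to (\ref{eqnPointwise}), which holds for \emph{every} point of $a_{1}+A'$. Splitting the average over $P_{2}$ into averages over translates of $B$ gives
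\begin{equation}\label{eqnSplit}
\frac{\eps^{2}}{40}\leq\E_{z_{0}\in P_{2}}\E_{y\in A'}\left|\E_{z\in B}\,u(z_{0}+z)h(a_{1}+z_{0}+y+z)e(\beta'(y,z)+\xi\cdot z)\right|.
\end{equation}

\subsection{Removing the Sparse Set}

Fix $z_{0}$, and put
\begin{equation*}
u_{0}(z)=u(z_{0}+z)e(\xi\cdot z-Q'(z)),\qquad h_{0}(y)=h(a_{1}+z_{0}+y)e(Q'(y)).
\end{equation*}
Since $\beta'(y,z)=Q'(y+z)-Q'(y)-Q'(z)$, the average over $y$ in (\ref{eqnSplit}) equals
\begin{equation}\label{eqnConv}
\E_{z\in B}\sum_{y}u_{0}(z)h_{0}(y+z)\gamma(y)
\end{equation}
for some function $\gamma$ with $|\gamma|=\mu_{A'}$.

Let $\Phi_{z_{0}}(v)=\kappa_{3}(v)\kappa_{3}(2v+\partial_{x'}z_{0})$ and $\fm(z_{0})=\int\Phi_{z_{0}}$. By the choice of $B$,
\begin{equation}\label{eqnW}
W_{x'}(z_{0}+z)=(1+O(\eta))\Phi_{z_{0}}(Q(z_{0}+z))\qquad(z\in B+B).
\end{equation}
Lemma \ref{lemEqui}(b) shows that the mean of this function over $B$ is $(1+O(\eta))\fm(z_{0})$. As $x'$ is typical, it follows that $\E_{z_{0}\in P_{2}}\fm(z_{0})\approx1$.

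Apply Lemma \ref{lemChang} to $\gamma$ on the box $B(\tau)$, with both $\eps$ and $\rho$ there equal to $\eps_{1}=\eps^{2}/10^{4}$. We obtain a refinement $B^{*}$ of $B(\tau)$, depending on $z_{0}$, which is a large box of dimension at most $n+L^{O(1)}$. It satisfies
\begin{equation*}
\lVert\hat{\gamma}\cdot(1-\hat{\mu}_{B^{*}})\rVert_{\infty}\leq7\eps_{1}.
\end{equation*}
We apply Lemma \ref{lemRes} to $\gamma-\gamma*\mu_{B^{*}}$ and the restrictions of $u_{0},h_{0}$ to $B$, taking
\begin{equation*}
\nu_{1}(z)=\Phi_{z_{0}}(Q(z_{0}+z))/\fm(z_{0}),\qquad\nu_{2}(y)=\nu(a_{1}+z_{0}+y).
\end{equation*}
Both have the required form, since $G$ is divisible. The lemma shows that replacing $\gamma$ by $\gamma*\mu_{B^{*}}$ changes (\ref{eqnConv}) by at most $15\eps_{1}\fm(z_{0})+O(\eta)$.

After this replacement, we can move the convolution onto $u_{0}$ using (\ref{eqnShift}). The result has modulus at most
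\begin{equation*}
\E_{z\in B}\left|\E_{y'\in B^{*}}u_{0}(z+y')\right|\cdot\E_{y\in A'}\nu_{2}(y+z)+O(\eta).
\end{equation*}
Expand the factor $\kappa_{3}$ defining $\nu_{2}$ by Lemma \ref{lemFourier}. Each non-constant term is $e(2\lambda\cdot\beta(y,z))$ times a function of $y$ and a function of $z$, so it contributes negligibly by Lemma \ref{lemEqui}(a). We may thus replace $\nu_{2}$ by $1+O(\eta)$. Averaging over $z_{0}$ and comparing with (\ref{eqnSplit}), we conclude that
\begin{equation}\label{eqnCorr}
\E_{z_{0}\in P_{2}}\E_{z\in B}\left|\E_{y\in B^{*}}u_{0}(z+y)\right|\geq\eps^{2}/50.
\end{equation}

\subsection{Obtaining a Positive Increment}

For $z_{0}\in P_{2}$, $z\in B$ and $\theta\in\T$, consider the weight
\begin{equation*}
y\mapsto\frac{\Phi_{z_{0}}(Q(z_{0}+z+y))}{\fm(z_{0})}\Big(1+\tfrac{1}{2}\cos2\pi\big(\xi\cdot(z+y)-Q'(z+y)+\theta\big)\Big)
\end{equation*}
on $B^{*}$. It has the shape required in (\ref{eqnInvConc}), with an $O(\eta^{-3})$-smooth function $F^{*}$, and its mean is at most $3/2+O(\eta)$. Suppose that (\ref{eqnInvConc}) fails for all of these weights, with $x_{1}=x'+2z_{0}+2z$. Choosing $\theta$ optimally and using (\ref{eqnW}), we get
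\begin{equation*}
\E_{y\in B^{*}}u(z_{0}+z+y)+\tfrac{1}{2}\left|\E_{y\in B^{*}}u_{0}(z+y)\right|\leq2c\eps^{4}\fm(z_{0}).
\end{equation*}
Write $I(x')=\E_{z\in P_{2}}W_{x'}(z)f(x'+2z)$. Averaging over $z$ and $z_{0}$, and using (\ref{eqnCorr}), gives
\begin{equation*}
I(x')\leq3c\eps^{4}-\eps^{2}/100\qquad(x'\in X).
\end{equation*}

For any other typical $x'$, take $B=B^{*}$ to be a refinement of $P_{2}(\tau)$ on which $\lVert\partial_{x'}y\rVert\leq\eta^{4}$, and use the same weights with the cosine omitted and $Q'=0$. If (\ref{eqnInvConc}) fails for these too, then $I(x')\leq3c\eps^{4}$. By (\ref{eqnX}), it follows that
\begin{equation*}
\E_{x'\in P}\,w(x')I(x')\leq4c\eps^{4}-c'\eps^{4},
\end{equation*}
where $c'>0$ is an absolute constant independent of $c$. But Lemma \ref{lemChange}(c) shows that the left side is $\approx\E_{P}fw=0$. Taking $c=c'/8$ gives a contradiction, and Proposition \ref{propInverse} follows. \qed

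\section{Linearising Frequencies}\label{secLin}

We now prove Proposition \ref{propLin}. The plan is that of Gowers \cite{Gow98}, together with the symmetry argument of Green and Tao \cite{GT08}. A different local inverse theorem, with polynomial rather than polylogarithmic increase in dimension, is proved in \cite{GT17}. The main point here is to avoid losing factors such as $2^{n}$ in density. We do so by only ever adding a box to a much smaller one.

In this section, \emph{dense} means of density at least $K^{-O(1)}$. A \emph{thin dilate} of a box of dimension $n'$ is its dilate by $(n'K)^{-C}$, with $C$ large enough for the argument at hand. Until \S\ref{subsecRandom}, distances and balls in $\T^{n}$ are taken with respect to $\lVert\cdot\rVert_{Z}$.

\subsection{Approximate Additive Relations}

Choose $b(a)$ of modulus $1$ on $A$, and set $b=0$ and $\phi=0$ elsewhere, so that
\begin{equation*}
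\E_{a\in P}\E_{z\in Z}\,b(a)u(z)h(a+z)e(\phi(a)\cdot z)\geq K^{-2}.
\end{equation*}
Let $T$ be a thin dilate of $Z$. Replace $(a,z)$ by $(a+t,z-t)$ and average over $t\in T$. The Cauchy--Schwarz inequality in $(a,z)$ removes $h$ and introduces a second variable $t'$, which we fix by the pigeonhole principle. With $\phi_{1}(a)=\phi(a+t')$ and $v_{t}(z)=u(z-t)\overline{u(z-t')}$, we obtain
\begin{equation*}
\E_{a\in P}\E_{t\in T}1_{A}(a+t)\left|\E_{z\in Z}\,v_{t}(z)e\big((\phi(a+t)-\phi_{1}(a))\cdot z\big)\right|\geq K^{-4}/4.
\end{equation*}

Suppose that a $1$-bounded function on $Z$ has correlation at least $\theta$ with each of $J$ characters whose frequencies are $\theta^{-2}$-separated. The Cauchy--Schwarz inequality and (\ref{eqnDual}) give $(J\theta)^{2}\leq J+J^{2}\theta^{2}/4$, so $J\leq2\theta^{-2}$. Thus the frequencies at which $v_{t}$ has correlation at least $K^{-4}/8$ are covered by $K^{O(1)}$ balls of radius $K^{O(1)}$. Let $\zeta(t)$ be the centre of the most popular of these balls. We obtain a dense set $E\subseteq P\times T$ and a number $1\leq\delta\leq K^{O(1)}$ such that
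\begin{equation}\label{eqnEdge}
a+t\in A\quad\text{and}\quad\lVert\phi(a+t)-\phi_{1}(a)-\zeta(t)\rVert_{Z}\leq\delta\qquad((a,t)\in E).
\end{equation}
After rounding, and increasing $\delta$ by $1$, we may assume that $\phi_{1}$ and $\zeta$ take values in $Y=(q^{-1}\Z/\Z)^{n}$, where $q$ is as large as we please.

\subsection{Bounding the Fibres}

Regard $E$ as a bipartite graph. By the graph lemma underlying the Balog--Szemer\'edi--Gowers theorem \cite[\S6.4]{TV}, there are dense sets $A_{1}\subseteq P$ and $T_{1}\subseteq T$ such that every $a\in A_{1}$ and $t\in T_{1}$ are joined by at least $K^{-O(1)}|P||T|$ paths of length three. In particular, each $t\in T_{1}$ has a dense set of neighbours. Let $T'$ be a thin dilate of $T$. By averaging, $T_{2}=T_{1}\cap(t_{0}+T')$ is dense in $t_{0}+T'$ for some $t_{0}$.

Let $a\in A_{1}$, $t\in T_{2}$ and $x=a+t$. Given a path $a,\tilde{t},\tilde{a},t$, put $y=\tilde{a}+\tilde{t}$ and $s=t-\tilde{t}$. By (\ref{eqnEdge}), $\phi_{1}(a)+\zeta(t)$ is within $3\delta$ of
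\begin{equation*}
\phi(x-s)-\phi(y)+\phi(y+s).
\end{equation*}
The pair $(y,s)$ determines the path. It lies in $(P+T)\times(t_{0}+T'+T)$, a set of size at most $4|P||T|$ which does not depend on $a$ or $t$. For fixed $x$, values of $\phi_{1}(a)+\zeta(t)$ more than $6\delta$ apart therefore use disjoint dense sets of pairs. So these values are covered by $K^{O(1)}$ balls of radius $6\delta$ with centres in $Y$.

In the group $\Z^{n}\times Y$, define
\begin{equation*}
\Xi=\{(a,\phi_{1}(a)+\xi):a\in A_{1},\ \lVert\xi\rVert_{Z}\leq n\delta\},\qquad\Theta=\{(t,\zeta(t)):t\in T_{2}\}.
\end{equation*}
For large $q$, a ball in $Y$ of radius $(n+6)\delta$ is at most $(1+7/n)^{n}=O(1)$ times as large as one of radius $n\delta$. Hence $|\Xi+\Theta|\leq K^{O(1)}|\Xi|$.

Pl\"unnecke's inequality \cite[\S6.5]{TV} now gives, for each $j\leq12$, a non-empty set $\Xi'\subseteq\Xi$ with $|\Xi'+j\Theta|\leq K^{O(1)}|\Xi'|$. Two points of $j\Theta$ which lie over the same point of $\Z^{n}$, and are more than $2n\delta$ apart, give disjoint translates of $\Xi'$. We conclude that
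\begin{equation}\label{eqnFibre}
\text{each fibre of $j\Theta$ is covered by $K^{O(1)}$ balls of radius $2n\delta$}\qquad(j\leq12).
\end{equation}

Let $T''$ be a thin dilate of $T'$, and choose a translate of $T''$ on which $T_{2}$ is dense. Consider the pairs $(t,s)\in T_{2}^{2}$ with $s$ in this translate. The sum $t+s$ takes at most $2|T'|$ values. By (\ref{eqnFibre}) with $j=2$ and the pigeonhole principle, there are $y_{*}\in\Z^{n}$, $\zeta_{*}\in\T^{n}$, and a set $S_{1}\subseteq T_{2}$ dense in this translate, such that
\begin{equation*}
y_{*}-s\in T_{2}\quad\text{and}\quad\lVert\zeta(s)+\zeta(y_{*}-s)-\zeta_{*}\rVert_{Z}\leq2n\delta\qquad(s\in S_{1}).
\end{equation*}

A \emph{defect} of a set $S\subseteq S_{1}$ is a value of $\sum_{i=1}^{6}(\zeta(s_{i})-\zeta(s_{i}'))$, where $s_{i},s_{i}'\in S$ and $\sum s_{i}=\sum s_{i}'$. Any defect is within $12n\delta$ of
\begin{equation*}
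\sum_{i=1}^{6}\left(\zeta(s_{i})+\zeta(y_{*}-s_{i}')\right)-6\zeta_{*},
\end{equation*}
and the sum here lies in the fibre of $12\Theta$ over $6y_{*}$. So all the defects of $S_{1}$ are covered by $K^{O(1)}$ balls of radius $14n\delta$.

\subsection{Passing to a Homomorphism}\label{subsecRandom}

Let $Z_{1}=Z(\tau_{1})$, where $\tau_{1}=1/(1400n^{2}\delta)$. By (\ref{eqnDual}), each defect differs from the centre of its ball by a frequency $\xi$ with $\lVert\xi\rVert_{Z_{1}}\leq1/(100n)$, and hence with $\lVert\xi\cdot z\rVert\leq1/100$ on $Z_{1}$.

If a centre $\xi$ has $\lVert\xi\rVert_{Z_{1}}\geq1$, then $|\E_{z\in Z_{1}}e(\xi\cdot z)|\leq1/4$. So $\lVert\xi\cdot z\rVert\geq1/10$ for at least a quarter of all $z\in Z_{1}$. A random choice therefore gives $z_{1},\dots,z_{J}\in Z_{1}$, with $J=O(\log K)$, such that every such centre has $\lVert\xi\cdot z_{j}\rVert\geq1/10$ for some $j$.

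Pass to a dense subset $S\subseteq S_{1}$ on which each $\zeta(s)\cdot z_{j}$ is confined to an arc of length $1/100$. The centre $\xi$ associated with a defect of $S$ then has $\lVert\xi\cdot z_{j}\rVert\leq7/100$ for every $j$, and so $\lVert\xi\rVert_{Z_{1}}<1$. Thus
\begin{equation}\label{eqnDefect}
\text{every defect $\xi$ of $S$ has $\lVert\xi\rVert_{Z_{1}}\leq2$.}
\end{equation}

By Lemma \ref{lemBog}, $2S-2S$ contains a refinement $B$ of $T''$ of dimension $n'\leq n+(\log2K)^{O(1)}$. For each $y\in B$, fix a representation $y=s_{1}+s_{2}-s_{3}-s_{4}$ and put $\psi(y)=\zeta(s_{1})+\zeta(s_{2})-\zeta(s_{3})-\zeta(s_{4})$. By (\ref{eqnDefect}),
\begin{equation*}
\lVert\psi(y+y')-\psi(y)-\psi(y')\rVert_{Z_{1}}\leq2\qquad(y,y',y+y'\in B).
\end{equation*}
Apply Lemma \ref{lemHU} to each coordinate of $\psi$ for which the corresponding side of $Z_{1}$ is at least $20$. The other coordinates contribute at most $10$ to $\lVert\cdot\rVert_{Z_{1}}$. We obtain a homomorphism $R:\Z^{n'}\to\T^{n}$ with $\lVert\psi-R\rVert_{Z_{1}}=O(n')$ on $B$.

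Let $B'=B(\rho(nn'K)^{-C})$, with $C$ large. By averaging, $S$ is dense on some translate $s_{0}+B'$. If $s_{0}+y$ and $s_{0}+y'$ lie in $S$, with $y,y'\in B'$, then (\ref{eqnDefect}) shows that
\begin{equation*}
\lVert\zeta(s_{0}+y)-\zeta(s_{0}+y')-\psi(y-y')\rVert_{Z_{1}}\leq2.
\end{equation*}
Every point of $S$ has a dense set of neighbours in the graph $E$. So for some $a\in P$, the set $A'$ of $y\in B'$ with $s_{0}+y\in S$ and $(a,s_{0}+y)\in E$ is dense in $B'$. Put $a_{1}=a+s_{0}$. By (\ref{eqnEdge}), we have $a_{1}+A'\subseteq A$, and there is a $\xi_{0}\in\T^{n}$ such that
\begin{equation*}
\lVert\phi(a_{1}+y)-R(y)-\xi_{0}\rVert_{Z_{1}}=O(n'+\delta)\qquad(y\in A').
\end{equation*}
Write $R(y,z)=R(y)\cdot z$, which is a bilinear form on $\Z^{n'}$. The box $B'$ refines $Z(2\rho(nn'K)^{-C})$, which is much smaller than $Z_{1}$. Hence, if $C$ is large enough,
\begin{equation}\label{eqnBilinear}
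\lVert\phi(a_{1}+y)\cdot z-R(y,z)-\xi_{0}\cdot z\rVert\leq\rho/(100K)\qquad(y\in A',\ z\in B').
\end{equation}

\subsection{The Symmetry Argument}

Let $B''$ be a thin dilate of $B'$. Take $a=a_{1}+y$ in (\ref{eqnLinHyp}), split the average over $Z$ into averages over translates of $B''$, and insert (\ref{eqnBilinear}). Averaging over $y\in A'$ and fixing the best translate gives
\begin{equation*}
\left|\E_{y\in B'}\E_{z\in B''}\,b_{1}(y)b_{2}(z)b_{3}(y+z)e(R(y,z))\right|\geq K^{-O(1)}
\end{equation*}
for some $1$-bounded functions $b_{i}$. Apply the Cauchy--Schwarz inequality in $y$, which introduces a second variable $z'\in B''$. Then substitute $y=x-z-z'$, where by (\ref{eqnShift}) we may let $x$ range over $B'$. The factors $b_{3}$ become $b_{3}(x-z')\overline{b_{3}(x-z)}$, and the phase becomes
\begin{equation*}
R(x,z)-R(x,z')-R(z,z)+R(z',z')+R(z,z')-R(z',z).
\end{equation*}
Fixing $x$, we find $1$-bounded functions $b_{4},b_{5}$ with
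\begin{equation*}
\left|\E_{z,z'\in B''}\,b_{4}(z)b_{5}(z')e\big(R(z,z')-R(z',z)\big)\right|\geq K^{-O(1)}.
\end{equation*}

By Lemma \ref{lemWeyl}, $B''$ has a refinement $P'$ of dimension $n'$ in whose coordinates $N_{i}'N_{j}'\lVert R_{ij}-R_{ji}\rVert\leq\rho/(4n'^{2})$, where $R_{ij}=R(e_{i},e_{j})$. Choose $g_{i}\in\T$ with $2g_{i}=R_{ii}$, and set
\begin{equation*}
Q'(y)=\sum_{i<j}R_{ij}y_{i}y_{j}+\sum_{i}g_{i}y_{i}^{2}.
\end{equation*}
The polar form of $Q'$ is within $\rho/4$ of $R$ on $P'\times P'$. Finally, $A'$ is dense on some translate $y_{0}+P'$, by averaging. Restrict to this translate, absorbing $y_{0}$ into $a_{1}$ and $R(y_{0},\cdot)$ into $\xi_{0}$. Then (\ref{eqnBilinear}) gives (\ref{eqnLinConc}). We have made a bounded number of refinements, each of cost $(n+\log(K/\rho))^{O(1)}$. This proves Proposition \ref{propLin}. \qed

\appendix

\section{Proofs of the Local Lemmas}\label{secApp}

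\begin{proof}[Proof of Lemma \ref{lemBohr}]
Let the torus be $\R^{m}/\Gamma$, and lift $\ell$ to a linear map $\tilde{\ell}:\R^{n}\to\R^{m}$. The symmetric convex body
\begin{equation*}
\{(x,v)\in\R^{n}\times\R^{m}:|x_{i}|\leq N_{i}+1/2,\ |\tilde{\ell}(x)-v|\leq\rho\}
\end{equation*}
has volume $|P|$ times that of a ball of radius $\rho$ in $\R^{m}$. We use two facts from the geometry of numbers \cite[\S3.5]{TV}. A symmetric convex body in $\R^{d}$ contains at least $2^{-d}\operatorname{vol}/\operatorname{covol}$ points of any lattice. Moreover, by the discrete John theorem, a proportion $\exp(-O(d^{3}))$ of these points form a proper symmetric progression of rank at most $d$. Apply this to the lattice $\Z^{n}\times\Gamma$, and project to $\Z^{n}$. The projection is injective on the progression, since $2\rho<1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemWeyl}]
Let $\theta=\beta(e_{i},e_{j})$, and suppose that $N_{i},N_{j}\geq K^{C}$. Fix all coordinates of $x$ except $x_{i}$, and all coordinates of $y$ except $y_{j}$, so that the average is still at least $1/K$. The Cauchy--Schwarz inequality and (\ref{eqnDual}) then show that $\lVert\theta h\rVert\leq K^{2}/N_{i}$ for $\gg K^{-2}N_{j}$ integers $h\in[2N_{j}]$.

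Vinogradov's lemma \cite[Lemma 3.2]{GT12} states that if $\theta h$ lies in an arc of length $\eps\leq\alpha/2$ for at least $\alpha H$ integers $h\in[H]$, where $\alpha<1/2$, then $\lVert q\theta\rVert\ll\eps\alpha^{-O(1)}/H$ for some positive integer $q\ll\alpha^{-O(1)}$. We obtain $q_{ij}\leq K^{O(1)}$ with $\lVert q_{ij}\theta\rVert\leq K^{O(1)}/(N_{i}N_{j})$.

Let $q$ be the product of all these $q_{ij}$. Take $P'=P(\rho K^{-C'}/q)$, with $C'$ large, and $p(y)=qy$. Sides shorter than $K^{C}$ become zero, and the remaining pairs satisfy the required bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemChang}]
We follow the Riesz product proof of Chang's lemma \cite{Chang}. Let $k_{0}=\lceil9\eps^{-2}\log(8K/\eps)\rceil$. Call $\xi_{1},\dots,\xi_{k}$ \emph{independent} if every non-trivial combination of them with coefficients in $\{-1,0,1\}$ has $\lVert\cdot\rVert_{P}\geq3^{k_{0}}$.

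Suppose that $\xi_{1},\dots,\xi_{k}$ are independent, that $k\leq k_{0}$, and that $|\hat{\gamma}(\xi_{j})|\geq\eps$ for each $j$. Choose $b_{j}$ of modulus $1$ so that $f(x)=\sum_{j}b_{j}e(-\xi_{j}\cdot x)$ satisfies $\sum|\gamma||f|\geq k\eps$. We have $e^{ty}\leq\cosh t+y\sinh t$ for $|y|\leq1$. Expanding the resulting product and using (\ref{eqnDual}) gives
\begin{equation*}
\E_{P}\exp(t\operatorname{Re}(\omega f))\leq2(\cosh t)^{k}\leq2e^{kt^{2}/2}\qquad(\omega=\pm1,\pm i).
\end{equation*}
Hence $\E_{P}\exp(t|f|/2)\leq8e^{kt^{2}/2}$ for $t>0$. Since $\eps\leq\sum|\gamma|\leq1$, Jensen's inequality yields $e^{tk\eps/2}\leq(8K/\eps)e^{kt^{2}/2}$. Taking $t=\eps/2$ shows that $k<k_{0}$.

Now take a maximal independent subset $\xi_{1},\dots,\xi_{k}$ of $\{\xi:|\hat{\gamma}(\xi)|\geq\eps\}$. Every member of that set is within $3^{k_{0}}$, in $\lVert\cdot\rVert_{P}$, of a combination of the $\xi_{j}$ with coefficients in $\{-1,0,1\}$. By Lemma \ref{lemBohr}, the box $P(\rho/(2n3^{k_{0}}))$ has a refinement on which $\lVert\xi_{j}\cdot y\rVert\leq\rho/(2k_{0})$ for all $j$. This refinement has the stated properties.
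\end{proof}

\begin{proof}[Proof of Lemma \ref{lemBog}]
This is Sanders' argument \cite{SanBog}, run on three scales. We use the Croot--Sisask lemma \cite{CS} in the following form (see \cite[\S4]{SanBog}). Let $A,T$ be finite subsets of an abelian group with $|A+T|\leq K'|A|$, and let $p\geq2$, $0<\eps<1$ and $f\in\ell^{p}$. Then some translate of $T$ has a subset $X$ of density at least $(2K')^{-O(p/\eps^{2})}$, such that translating $f*\mu_{A}$ by any element of $X$ changes it by at most $\eps\lVert f\rVert_{p}$ in $\ell^{p}$.

Put $\tau=1/(4nK)$, $P'=P(\tau)$ and $P''=P'(\tau)$. By averaging, some translate of $S$ contains a set $S'\subseteq P'$ of density at least $1/(2K)$. Then $|S+S'|\leq2K|S|$ and $|P''-S'|\leq4K|S'|$. Define
\begin{equation*}
g=1_{S+S'}*\mu_{-S'},\qquad\psi(y)=\E_{x\in S}\,g(x+y).
\end{equation*}
Then $\psi(0)=1$, the support of $\psi$ lies in $2S-2S$, and $\lVert\hat{\psi}\rVert_{1}\leq\lVert g\rVert_{2}\lVert\mu_{S}\rVert_{2}\leq\sqrt{2K}$.

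Let $k=\lceil\log16K\rceil$. Apply the Croot--Sisask lemma with $A=-S'$, $T=P''$, $f=1_{S+S'}$, $p=2+\log2K$ and $\eps=1/(24k)$. The resulting set $X$ has density at least $\exp(-(\log2K)^{O(1)})$. By H\"older's inequality,
\begin{equation*}
|\psi(y+t)-\psi(y)|\leq2k\eps(2K)^{1/p}\leq1/4\qquad(y\in\Z^{n},\ t\in kX-kX).
\end{equation*}
So the convolution $\psi'$ of $\psi$ with $k$ copies of $\mu_{X}*\mu_{-X}$ is uniformly within $1/4$ of $\psi$.

Apply Lemma \ref{lemChang} to a translate of $\mu_{X}$ on $P''$, with $\eps=1/2$ and $\rho=1/(100K)$. For $y$ in the resulting refinement, Fourier inversion gives
\begin{equation*}
|\psi'(y)-\psi'(0)|\leq\sqrt{2K}\max(2\cdot4^{-k},2\pi\rho)\leq1/4.
\end{equation*}
Hence $\psi(y)\geq1/4$, and so $y\in2S-2S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemHU}]
This is a version of the Hyers--Ulam stability theorem. We have $\lVert\psi(0)\rVert\leq\theta$ and $\lVert\psi(x)+\psi(-x)\rVert\leq2\theta$, and each point of $P$ is a sum of $n$ points on the axes. It therefore suffices to treat a map $\psi:\{0,\dots,N\}\to\T$ with $N\geq1$.

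Choose real lifts $\tilde{\psi}(j)$ with $|\tilde{\psi}(0)|\leq\theta$ and $|\tilde{\psi}(j+1)-\tilde{\psi}(j)-\tilde{\psi}(1)|\leq\theta$. The quantity $\tilde{\psi}(a+b)-\tilde{\psi}(a)-\tilde{\psi}(b)$ is always within $\theta$ of an integer, and it changes by at most $2\theta$ when $b$ increases by $1$. By induction on $b$, its modulus is at most $\theta$.

Let $g(j)=\tilde{\psi}(j)-j\tilde{\psi}(N)/N$, and let $\mu=\max|g|$. Since $|g(j)+g(N-j)|\leq\theta$, there is a $j\leq N/2$ with $|g(j)|\geq\mu-\theta$. Then $\mu\geq|g(2j)|\geq2\mu-3\theta$, so $\mu\leq3\theta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bra28} A. Brauer, \emph{\"Uber Sequenzen von Potenzresten}, Sitzungsber. Preuss. Akad. Wiss. (1928), 9--16.

\bibitem{Chang} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002), 399--419.

\bibitem{Chapman} J. Chapman, \emph{Partition regularity and multiplicatively syndetic sets}, arXiv:1902.01149.

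\bibitem{CP} J. Chapman and S. Prendiville, \emph{On the Ramsey number of the Brauer configuration}, arXiv:1904.07567.

\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{CwS} K. Cwalina and T. Schoen, \emph{Tight bounds on additive Ramsey-type numbers}, J. Lond. Math. Soc. \textbf{96} (2017), 601--620.

\bibitem{Gow98} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. \textbf{8} (1998), 529--551.

\bibitem{GT08} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^{3}(G)$ norm}, Proc. Edinb. Math. Soc. \textbf{51} (2008), 73--153.

\bibitem{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{GT17} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, III: a polylogarithmic bound for $r_{4}(N)$}, Mathematika \textbf{63} (2017), 944--1040.

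\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.

\bibitem{OAI} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint (September 2026), \url{github.com/openai/math}.

\bibitem{Pre24} S. Prendiville, \emph{An inverse theorem for the Gowers $U^{3}$-norm relative to quadratic level sets}, arXiv:2409.07962.

\bibitem{SanBog} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{SanBoot} T. Sanders, \emph{Bootstrapping partition regularity of linear systems}, arXiv:1904.07581.

\bibitem{SanRado} T. Sanders, \emph{On Rado's single equation theorem}, arXiv:2603.18179.

\bibitem{SanMod} T. Sanders, \emph{Modular Schur numbers}, arXiv:2604.23738.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

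\end{thebibliography}

\end{document}
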